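\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\Seg}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Summable small cancellation]{Summable small cancellation and $\cat(0)$ $2$-complexes of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a presentation with finitely many generators and any number of relators, let $m(n)$ be the length of the shortest relator that contains a piece of length $n$. We prove that if $\sum_n 1/m(n)<1/6$, then the group acts properly, with undistorted orbits, on a two-dimensional $\cat(0)$ complex of bounded geometry. If the presentation is finite, the group acts geometrically on a two-dimensional $\cat(-1)$ complex. This extends the theorem of Gromov and Brown on uniform small cancellation to pieces of unbounded length and to infinite presentations. As applications, we obtain a Rips construction for arbitrary finitely generated groups, and an infinite two-generator group without non-trivial finite quotients that acts freely on such a complex.
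\end{abstract}

\maketitle

\section{Introduction}

\subsection{Small cancellation and curvature}

Small cancellation is usually described as a combinatorial form of non-positive curvature in dimension two. It is a long-standing problem to decide when this description can be taken literally, that is, when a small cancellation group acts properly on a two-dimensional $\cat(0)$ complex.

Much is known if the dimension is allowed to grow. Wise \cite{wise} showed that groups with a finite $C'(1/6)$ or $C'(1/4)$-$T(4)$ presentation act geometrically on $\cat(0)$ cube complexes, and Jankiewicz \cite{jankiewicz} showed that the dimension of these complexes cannot be bounded. For infinite $C'(1/6)$ presentations, Arzhantseva and Osajda \cite{AO} obtained proper actions on cube complexes, which in general have infinite dimension.

In dimension two, the best result we know is due to Brown \cite{brown}, who carried out a construction suggested by Gromov \cite{gromov}. It gives a geometric action on a $\cat(-1)$ complex under the \emph{uniform} $C'(1/6)$ condition, which asks that every piece be shorter than one sixth of the \emph{shortest} relator. Uniformity bounds the length of all pieces. With finitely many generators it therefore allows only finitely many relators, and it misses the infinitely presented groups that small cancellation is most often used to build.

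In this paper we replace uniformity by the convergence of a series. The complexes we obtain have \emph{bounded geometry}: there is a function $N(r,\varepsilon)$, called a \emph{covering bound}, such that every ball of radius $r$ is covered by $N(r,\varepsilon)$ balls of radius $\varepsilon$. This is the standard substitute for a lower curvature bound, and it is known to restrict the groups that can act. For instance, Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} recently proved that a finitely generated group of finite exponent acting properly on a complete $\cat(0)$ space of bounded geometry is finite. Our results show that the class of groups with such an action is nevertheless very large, already in dimension two.

\subsection{Statements of the results}

Let $S$ be a finite set and let $R$ be a set of non-empty cyclically reduced words over $S^{\pm1}$. Let $R^*$ be the set of cyclic permutations of the words of $R$ and of their inverses. A \emph{piece} is a common prefix of two distinct words of $R^*$. For $r\in R^*$, let $p(r)$ be the largest length of a piece that begins a cyclic permutation of $r$ or $r^{-1}$, with the convention that $p(r)=1$ if there is no non-empty such piece. We set
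\[
m(n)=\min\{\,|r| : r\in R,\ p(r)\geq n\,\},\qquad
\sigma(R)=\sum_{n\geq1}\frac1{m(n)},
\]
where $\min\emptyset=\infty$ and $1/\infty=0$. We say that $R$ satisfies \emph{summable small cancellation} if either
\begin{itemize}
\item $\sigma(R)<1/6$, or
\item $\sigma(R)<1/4$ and $R$ satisfies the condition $T(4)$.
\end{itemize}
The \emph{gap} of $R$ is $1/6-\sigma(R)$ in the first case and $1/4-\sigma(R)$ in the second.

\begin{thmi}[Bounded geometry]\label{thm main}
Let $G=\langle S\mid R\rangle$, where $S$ is finite and $R$ satisfies summable small cancellation. Then $G$ acts properly by isometries on a proper, piecewise Euclidean $\cat(0)$ complex $X$ of dimension two, with the following properties.
\begin{enumerate}
\item The space $X$ has a covering bound that depends only on $|S|$ and on a positive lower bound for the gap.
\item There are $o\in X$ and $C\geq1$ such that $|g|_S/C\leq d(o,go)\leq|g|_S$ for all $g\in G$. The constant $C$ depends only on a positive lower bound for the gap.
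\item The action is free if no relator is a proper power, and cocompact if $R$ is finite.
\end{enumerate}
\end{thmi}

\begin{thmi}[Negative curvature]\label{thm hyp}
If moreover $R$ is finite, then $G$ acts properly and cocompactly on a piecewise hyperbolic $\cat(-1)$ complex of dimension two.
\end{thmi}

The hypothesis is easy to test. Suppose that $R$ is a union of blocks $R_i$, and that $p(r)\leq p_i$ and $|r|\geq L_i$ for all $r\in R_i$, pieces being computed in $R$. Then $1/m(n)\leq\sum_{i\,:\,p_i\geq n}1/L_i$, and so
\begin{equation}\label{eq blocks}
\sigma(R)\leq\sum_i\frac{p_i}{L_i}.
\end{equation}
The case of one block is the uniform condition. The hypothesis also allows relators of every large length, with pieces of almost linear size. Indeed, fix $c,\varepsilon>0$, and suppose that every relator satisfies
\[
|r|\geq L_0\quad\text{and}\quad p(r)\leq \frac{c\,|r|}{(\log|r|)^{1+\varepsilon}}.
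\]
Then $m(n)\geq\max\{L_0,\ n(\log n)^{1+\varepsilon}/c\}$. By dominated convergence, $\sigma(R)<1/6$ as soon as $L_0$ is large in terms of $c$ and $\varepsilon$.

\subsection{Applications}

Rips \cite{rips} showed that every finitely presented group is the quotient of a small cancellation group by a two-generator subgroup. Theorem~\ref{thm main} gives a geometric version for all finitely generated groups.

\begin{cori}[Rips construction]\label{cor rips}
For every group $Q$ with $k$ generators, there is an exact sequence
\[
1\to K\to G\to Q\to1
\]
in which $K$ is generated by two elements and $G$ acts freely and properly on a proper two-dimensional $\cat(0)$ complex, whose covering bound depends only on $k$.

In particular, one covering bound accommodates continuum many non-isomorphic finitely generated groups, including groups with unsolvable word problem.
\end{cori}

Margulis asked to what extent groups acting on Hadamard manifolds must be linear, see the discussion in \cite[\S1.2]{HIJKW}. For two-dimensional complexes of bounded geometry, no trace of linearity remains. The presentation below is a variant of an example of Pride \cite{pride}.

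\begin{cori}\label{cor pride}
There is an infinite group with two generators that acts freely and properly on a proper two-dimensional $\cat(0)$ complex of bounded geometry and has no non-trivial finite quotient. It has no non-trivial finite-dimensional representation over any field.
\end{cori}

Finally, bounded geometry gives no bound on the length of the shortest element of infinite order.

\begin{cori}\label{cor torsion}
For every $n\geq1$, there is an infinite group $G_n=\langle a,b\rangle$ in which all elements of length at most $n$ have finite order, together with a geometric action of $G_n$ on a two-dimensional $\cat(0)$ complex $X_n$. The covering bound of $X_n$ is independent of $n$, and some point of $X_n$ is moved at most $1$ by $a$ and by $b$.
\end{cori}

\begin{rem}
We do not settle the problem for all $C'(1/6)$ presentations. The series $\sigma(R)$ may be large, or diverge, when long pieces occur at many scales, and we do not prove that its convergence is necessary. Nor do we decide whether an infinite finitely generated torsion group can act properly on a $\cat(0)$ space of bounded geometry.
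\end{rem}

\subsection{Structure of the proof}

Gromov and Brown fill the relators with discs and fold these discs together along pieces. We keep this idea. The difficulty is that discs of very different sizes must be isometric wherever they are folded, and that infinitely many of them contain a given edge.

We therefore build the discs out of common parts. Each short subpath of a relator contributes one Euclidean kite, whose shape depends only on the length of the subpath. Two relators share exactly the kites of the subpaths they have in common. They thus separate gradually, and only boundedly many polygons meet at any point.

The kites of a relator form an annulus. Once we reach subpaths that are too long to be pieces, we close this annulus by a flat cap. For the cap to fit, the kites of level $n$ must turn by at least $2\pi/m(n)$ per edge. The top angles of the kites start from $2\pi/3$, increase by these amounts, and must remain below $\pi$. This is the inequality $\sigma(R)<1/6$.

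\subsection{Structure of the article}

Section~\ref{sec prelim} collects what we need on relator cycles and on polygonal complexes. In Section~\ref{sec complex} we construct the complex and study its links. Theorems~\ref{thm main} and~\ref{thm hyp} are proved in Section~\ref{sec proofs}, and the corollaries in Section~\ref{sec appl}.

\section{Relator cycles and polygonal complexes}\label{sec prelim}

\subsection{Relator cycles}

We use the condition $T(4)$ in the following form: there are no letters $x,y,z\in S^{\pm1}$ such that $x^{-1}y$, $y^{-1}z$ and $z^{-1}x$ are all subwords of words of $R^*$.

Until the end of Section~\ref{sec proofs}, we fix $G=\langle S\mid R\rangle$ as in Theorem~\ref{thm main}. We put $q=3$ in the first case of the definition of summable small cancellation and $q=4$ in the second, so that
\[
\sigma(R)<\frac12-\frac1q .
\]
The sequence $m(n)$ is non-decreasing, and $m(n)\leq|r|$ whenever $n\leq p(r)$. Hence $p(r)/|r|\leq\sigma(R)$. It follows that $R$ satisfies $C'(1/6)$ or $C'(1/4)$-$T(4)$, and that all relators have length at least $5$. We may thus use the following classical theorem.

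\begin{thm}[Greendlinger, see {\cite[Theorem V.4.4]{LS}}]\label{thm green}
Under $C'(1/6)$ or $C'(1/4)$-$T(4)$, every non-empty reduced word that is trivial in $G$ has a subword $v$ which is a prefix of some $r\in R^*$ with $|v|>|r|/2$.
\end{thm}

In particular, the Cayley graph $\Gamma$ of $(G,S)$ is a simplicial graph of valence $2|S|$. The group $G$ acts on it freely and without inversions. By a \emph{path} we mean an embedded unoriented edge path in $\Gamma$, possibly reduced to a vertex. The stabilizer of a path is trivial, since an element reversing it would fix a vertex or invert an edge.

\begin{lem}\label{lem cycles}
Every word $r\in R^*$, read from any vertex of $\Gamma$, traces an embedded cycle $c$. A subpath of $c$ of length greater than $p(r)$ lies in no other cycle of this kind.
\end{lem}

\begin{proof}
By the definition of $p$, two words $r,r'\in R^*$ with a common prefix of length greater than $p(r)$ are equal. This gives the second assertion.

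Suppose that the cycle is not embedded. Then some cyclic permutation of $r$ has the form $uu'$, where $u$ and $u'$ are non-empty and trivial in $G$. We may assume $|u|\leq|r|/2$. By Theorem~\ref{thm green}, a subword $v$ of $u$ is a prefix of some $r'\in R^*$ with $|v|>|r'|/2>p(r')$. As $v$ also begins a cyclic permutation of $r$, this permutation equals $r'$. Hence $|v|>|r|/2$, a contradiction.
\end{proof}

We call these subgraphs \emph{relator cycles}, and we write $|c|=|r|$ and $p(c)=p(r)$.

\subsection{Polygonal complexes}

Let $0<\eta\leq1$. A simple Euclidean polygon, not necessarily convex, is \emph{$\eta$-thick} if its sides have length at most $1$ and each vertex is at distance at least $\eta$ from every side that does not contain it.

In such a polygon, disjoint sides are at distance at least $\eta$. If two sides make an angle $\theta<\pi/2$, then $\sin\theta\geq\eta$, as one sees from the far endpoint of the shorter side.

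The \emph{link} of a vertex in a polygonal complex is the metric graph with one edge for each corner at this vertex, of length equal to the angle of the corner. The \emph{girth} of a metric graph is the least length of an embedded cycle.

\begin{lem}\label{lem polygons}
Let $Y$ be a connected complex obtained by gluing $\eta$-thick polygons along their sides, with at most $N$ corners at each vertex. Then $Y$, with its length metric, is proper and has a covering bound depending only on $\eta$ and $N$. If $Y$ is simply connected and all links have girth at least $2\pi$, then $Y$ is $\cat(0)$.
\end{lem}

\begin{proof}
The open ball of radius $\eta$ about a vertex is a union of at most $N$ Euclidean sectors. Now let $z$ be a point of an edge at distance at least $\eta/4$ from both ends. In each polygon containing this edge, $z$ is at distance at least $\eta^2/4$ from the other sides. So the open ball of radius $\eta^2/4$ about $z$ is a union of at most $N$ half-discs.

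Put $\rho=\eta^2/16$. A closed ball of radius $\rho$ that misses the $1$-skeleton is a Euclidean disc. One that meets the $1$-skeleton lies in a ball of one of the two kinds above. In all cases, it is contained in the union of at most $N$ images of planar sectors of radius at most $1$ under $1$-Lipschitz maps. Hence closed $\rho$-balls are compact, with covering numbers bounded in terms of $\eta$ and $N$.

If a ball of radius $r$ is covered by some balls of radius $\rho/2$, then the concentric ball of radius $r+\rho/2$ is covered by the concentric balls of radius $\rho$. By induction, all closed balls are compact, and we obtain the covering bound.

For the last assertion, triangulate each polygon by diagonals. This only subdivides the links. Every point has a neighbourhood isometric to a ball in a finite subcomplex, so $Y$ is locally $\cat(0)$ by the link condition \cite[II.5.2, II.5.6]{BH}. We conclude by the Cartan--Hadamard theorem \cite[II.4.1]{BH}.
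\end{proof}

\section{The complex of subpaths}\label{sec complex}

\subsection{The model polygons}\label{sec models}

Set
\[
t_n=\frac{2\pi}{m(n)},\qquad
\alpha_n=\frac{2\pi}{q}+t_1+\dots+t_n,\qquad
\delta=\pi-\frac{2\pi}{q}-2\pi\sigma(R).
\]
The number $\delta$ is $2\pi$ times the gap. The sequence $(t_n)$ is non-increasing, and for all $n\geq0$,
\[
\pi/2\leq\alpha_n\leq\pi-\delta .
\]
We use three kinds of polygons.

\smallskip
\emph{The triangle.} Let $K_1$ be the isosceles triangle with base of length $1$ and top angle $\alpha_1$. Denote by $\ell_1$ the length of its two other sides.

\smallskip
\emph{The kites.} For $n\geq2$, let $K_n$ be the Euclidean kite whose two lower sides have length $\ell_{n-1}$, with
\begin{itemize}
\item angle $\alpha_n$ at the top vertex,
\item angle $\pi-\alpha_{n-1}$ at each of the two lateral vertices,
\item angle $\alpha_{n-1}-t_n$ at the bottom vertex.
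\end{itemize}
These angles add up to $2\pi$. Denote by $\ell_n$ the length of the two upper sides. Since $t_n\leq t_{n-1}$, the bottom angle satisfies
\begin{equation}\label{eq bottom}
\alpha_{n-1}-t_n\geq\alpha_{n-2}.
\end{equation}

\smallskip
\emph{The caps.} Let $c$ be a relator cycle, and put $L=|c|$ and $p=p(c)$. As $m(p)\leq L$, we have
\begin{equation}\label{eq valley}
\alpha_p-\frac{2\pi}{L}\geq\alpha_{p-1}.
\end{equation}
Consider the Euclidean triangle $OVP$ with $|VP|=\ell_p$ and angles
\begin{equation}\label{eq cap}
\frac\pi L\ \text{ at } O,\qquad
\frac{\alpha_p}2-\frac\pi L\ \text{ at } V,\qquad
\pi-\frac{\alpha_p}2\ \text{ at } P.
\end{equation}
Reflecting it repeatedly in the sides through $O$, we get $2L$ triangles that form a simple planar polygon $D_c$ with \emph{centre} $O$. This polygon has $2L$ sides of length $\ell_p$. Its vertices are alternately copies of $V$, with angle $\alpha_p-2\pi/L$, and copies of $P$, with angle $2\pi-\alpha_p$.

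\begin{lem}\label{lem thick}
Let $\eta=\frac1{10}\sin(\delta/2)$. Then $1/10\leq\ell_n\leq1$ for all $n$, and all the polygons $K_n$ and $D_c$ are $\eta$-thick. Moreover, any two points $y,z$ on the boundary of one of these polygons are joined in the boundary by a path of length at most $5|y-z|/\eta$.
\end{lem}

\begin{proof}
We have $\ell_1=1/(2\sin(\alpha_1/2))\in[1/2,1]$. The law of sines in half of $K_n$ gives
\[
\frac{\ell_n}{\ell_{n-1}}=\frac{\sin(\alpha_n/2-t_n)}{\sin(\alpha_n/2)} .
\]
Both arguments lie in $[\pi/4,\pi/2]$, by \eqref{eq bottom}. On this interval, the derivative of $\log\sin$ lies in $[0,1]$. So the ratio lies in $[e^{-t_n},1]$. As $\sum t_n\leq\pi/2$, we get
\[
1\geq\ell_n\geq\tfrac12e^{-\pi/2}>\tfrac1{10}.
\]

The polygon $K_n$ is a triangle or a convex quadrilateral, with sides of length at least $1/10$ and angles in $[\delta/2,\pi-\delta]$. Each vertex is adjacent to an endpoint of every side that does not contain it. It is therefore at distance at least $\eta$ from that side.

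In $D_c$, the angle of $OVP$ at $P$ is obtuse, so the boundary stays at distance at least $|OP|$ from $O$. Seen from $O$, a vertex and a side not containing it are separated by an angle of at least $\pi/L$. By the law of sines and \eqref{eq valley}, their distance is at least
\begin{equation}\label{eq radius}
|OP|\sin\frac\pi L=\ell_p\sin\Big(\frac{\alpha_p}2-\frac\pi L\Big)\geq\frac1{10}\sin\frac\pi4\geq\eta .
\end{equation}

We turn to the last assertion. It is clear if $y$ and $z$ lie on one side. If they lie on adjacent sides making an angle $\theta\leq\pi$, the path through the common vertex has length at most $|y-z|/\sin(\theta/2)\leq2|y-z|/\eta$. If they lie on opposite sides of a kite, then $|y-z|\geq\eta$, and half the perimeter is at most $2$.

In the remaining case, $y$ and $z$ lie on $\partial D_c$, and the arc between them that subtends the smaller angle at $O$ contains exactly $j\geq1$ full sides. This arc has length at most $j+2\leq3j$. Using \eqref{eq radius},
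\[
|y-z|\geq2|OP|\sin\frac{j\pi}{2L}\geq\frac{2j}{L}\,|OP|\geq\frac{2j\eta}{\pi}.
\]
The claim follows, since $3\pi/2<5$.
\end{proof}

\subsection{The construction}

Let $\Seg$ be the set of paths consisting of the vertices of $\Gamma$, the edges of $\Gamma$, and the subpaths of length at most $p(c)$ of each relator cycle $c$. This set is $G$-invariant and closed under taking subpaths.

The complex $X$ has a vertex $x_u$ for each $u\in\Seg$. When $u$ is a vertex of $\Gamma$, we identify $x_u$ with $u$. The edges of $X$ are of two kinds:
\begin{itemize}
\item the edges of $\Gamma$, of length $1$;
\item for each $u\in\Seg$ of length $n\geq1$ and each of its two subpaths $u'$ of length $n-1$, an edge $[x_{u'},x_u]$ of length $\ell_n$.
\end{itemize}
We attach the following polygons.
\begin{itemize}
\item For each edge $u$ of $\Gamma$, a copy $K_u$ of $K_1$, with base $u$ and top vertex $x_u$.
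\item For each $u\in\Seg$ of length $n\geq2$, a copy $K_u$ of $K_n$. Its top vertex is $x_u$. Its lateral vertices correspond to the two subpaths of $u$ of length $n-1$, and its bottom vertex to their intersection.
\item For each relator cycle $c$, the cap $D_c$. It is attached along the cycle of $X$ that visits alternately the vertices $x_u$ with $u\subset c$ of length $p(c)$ and of length $p(c)-1$. The copies of $P$ go to the former, and the copies of $V$ to the latter.
\end{itemize}
The side lengths match, and the symmetry of the model polygons makes the gluing independent of orientations. So $G$ acts on $X$ by cellular isometries.

\begin{lem}\label{lem sc}
The complex $X$ is simply connected.
\end{lem}

\begin{proof}
Let $X_n$ be the union of $\Gamma$ and of the polygons $K_u$ with $|u|\leq n$. For $|u|=n$, the vertex $x_u$ and the two upper sides of $K_u$ belong to no other polygon of $X_n$. Hence $X_n$ deformation retracts onto $X_{n-1}$. The inclusion of $\Gamma$ in $X'=\bigcup X_n$ therefore induces an isomorphism of fundamental groups.

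For a relator cycle $c$, the polygons $K_u$ with $u\subset c$ and $|u|\leq p(c)$ form an annulus between $c$ and $\partial D_c$. So attaching the caps to $X'$ kills the relator cycles. These normally generate $\pi_1(\Gamma)$.
\end{proof}

\subsection{The links}

Small cancellation enters through the following consequence of Lemma~\ref{lem cycles}.

\begin{lem}\label{lem unique}
Let $w$ be a subpath of length $p(c)+1$ of a relator cycle $c$. Then $w\notin\Seg$, and $c$ is the only relator cycle containing $w$.
\end{lem}

\begin{proof}
The second assertion is part of Lemma~\ref{lem cycles}. Since $|w|\geq2$, the path $w$ could belong to $\Seg$ only as a subpath of a relator cycle $c'$ with $p(c')\geq|w|$, and such a cycle would differ from $c$.
\end{proof}

\begin{prop}\label{prop links}
Every vertex of $X$ lies in at most $6|S|^2$ corners, and its link has girth at least $2\pi$.
\end{prop}

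\begin{proof}
\emph{Vertices of $\Gamma$.} Let $v$ be such a vertex. Each edge $e$ of $\Gamma$ at $v$ gives two vertices of the link. The direction of $e$ is a leaf and lies on no cycle. It is joined, by a corner of $K_e$, to the direction of $x_e$.

Every other corner joins the directions of $x_e$ and $x_{e'}$, where $e'e$ is a subpath of a relator cycle with midpoint $v$. It belongs either to the kite $K_{e'e}$ or to a cap $D_c$ with $p(c)=1$. By Lemma~\ref{lem unique}, there is at most one such corner for each pair $\{e,e'\}$. By \eqref{eq bottom} and \eqref{eq valley}, its angle is at least $\alpha_0=2\pi/q$.

An embedded cycle thus has at least three edges, and at least four under $T(4)$. In both cases its length is at least $2\pi$. The number of corners is at most $2|S|+\binom{2|S|}{2}\leq6|S|^2$.

\smallskip
\emph{The other vertices.} Let $u\in\Seg$ have length $n\geq1$. Orient $u$. Let $u^l$ be $u$ without its last edge, and $u^r$ be $u$ without its first edge. The vertices of the link of $x_u$ correspond to $u^l$, to $u^r$, to the right extensions $ue\in\Seg$, and to the left extensions $e'u\in\Seg$. The corners at $x_u$ are the following.
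\[
\begin{array}{c|l|c|l}
\text{type} & \text{polygon} & \text{endpoints} & \text{angle}\\ \hline
1 & K_{ue} & u^r,\ ue & \pi-\alpha_n\\
1 & K_{e'u} & u^l,\ e'u & \pi-\alpha_n\\
2 & K_u & u^l,\ u^r & \alpha_n\\
2 & D_c \text{ with } u\subset c,\ p(c)=n & u^l,\ u^r & 2\pi-\alpha_n\\
3 & K_{e'ue} & e'u,\ ue & \geq\alpha_n\\
3 & D_c \text{ with } e'ue\subset c,\ p(c)=n+1 & e'u,\ ue & \geq\alpha_n
\end{array}
\]
The last two inequalities are \eqref{eq bottom} and \eqref{eq valley}.

By Lemma~\ref{lem unique}, each pair $(e',e)$ carries at most one edge of type~3. By the same lemma, a cap giving an edge of type~2 is determined by the edge that follows $u$ in its cycle. With $d=2|S|-1$, there are thus at most $2d+(1+d)+d^2\leq6|S|^2$ corners.

An embedded cycle with two edges consists of two edges of type~2. At most one of them comes from $K_u$, so its length is at least $\alpha_n+(2\pi-\alpha_n)=2\pi$.

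The link is bipartite: one class consists of $u^l$ and the right extensions, the other of $u^r$ and the left extensions. So every other embedded cycle has at least four edges. The edges of type~1 form two disjoint stars, centred at $u^r$ and at $u^l$, and each edge of type~2 or~3 joins one star to the other. A cycle must therefore contain at least two edges of type~2 or~3, and these have length at least $\alpha_n$. All edges have length at least $\pi-\alpha_n$, because $\alpha_n\geq\pi/2$. The cycle thus has length at least
\[
2\alpha_n+2(\pi-\alpha_n)=2\pi .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec proofs}

\subsection{Bounded geometry}

\begin{lem}\label{lem stab}
The only points of $X$ with non-trivial stabilizer are centres of caps. The stabilizer of the centre of $D_c$ is finite, and it is trivial unless $c$ is labelled by a proper power.
\end{lem}

\begin{proof}
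The stabilizer of a point preserves the open cell containing it. If this cell is not a cap, its stabilizer preserves a path of $\Gamma$, and is trivial.

The stabilizer of $D_c$ is that of $c$. It acts on $c$ freely and without inversions, hence as a finite group of rotations. A non-trivial rotation fixes only the centre of $D_c$. As it preserves the labels, it exists only if the label of $c$ is a proper power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
By Lemma~\ref{lem thick}, Lemma~\ref{lem sc} and Proposition~\ref{prop links}, the complex $X$ satisfies all the hypotheses of Lemma~\ref{lem polygons}, with $N=6|S|^2$ and $\eta=\frac1{10}\sin(\delta/2)$. So $X$ is proper and $\cat(0)$, and (1) holds.

A compact set meets finitely many cells, and cell stabilizers are finite. Hence the action is proper. If $R$ is finite, the paths of $\Seg$ have bounded length, and there are finitely many orbits of cells. Together with Lemma~\ref{lem stab}, this proves (3).

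For (2), let $o$ be the identity vertex of $\Gamma$. The edges of $\Gamma$ have length $1$, so $d(o,go)\leq|g|_S$. Conversely, the geodesic from $o$ to $go$ is a concatenation of finitely many arcs, each lying in one polygon and having its ends on the boundary of that polygon. By Lemma~\ref{lem thick}, we can replace it by a path in the $1$-skeleton of length at most $5\,d(o,go)/\eta$.

Now map the $1$-skeleton to $\Gamma$ as follows. Take the identity on $\Gamma$, send $x_u$ to the midpoint of $u$, and send each edge $[x_{u'},x_u]$ linearly onto the half-edge joining the midpoints of $u'$ and $u$. Since $\ell_n\geq1/10$, this multiplies lengths by at most $5$. We conclude that $|g|_S\leq25\,d(o,go)/\eta$.
\end{proof}

\subsection{Negative curvature}

\begin{proof}[Proof of Theorem~\ref{thm hyp}]
We first make the link condition strict. Let $M\geq1$ be an upper bound for the numbers $p(r)$, so that the paths of $\Seg$ have length at most $M$. For a small $\varepsilon>0$, repeat the construction with
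\[
t_n=\frac{2\pi}{m(n)}+(M+5-n)\,\varepsilon\qquad(1\leq n\leq M).
\]
We still have $\alpha_M<\pi$ if $\varepsilon$ is small enough. The sequence $(t_n)$ is now strictly decreasing, so the inequality \eqref{eq bottom} is strict.

In the definition of the cap, replace the angles \eqref{eq cap} by
\[
\frac\pi L+\varepsilon\ \text{ at } O,\qquad
\frac{\alpha_p}2-\frac\pi L-2\varepsilon\ \text{ at } V,\qquad
\pi-\frac{\alpha_p}2+\varepsilon\ \text{ at } P.
\]
Glue $2L$ copies of this triangle abstractly around $O$, and regard $O$ as a vertex. Its link is a circle of length $2\pi+2L\varepsilon$. The angle of the cap at a copy of $P$ is $2\pi-\alpha_p+2\varepsilon$. At a copy of $V$, it is
\[
\alpha_p-\frac{2\pi}L-4\varepsilon\geq\alpha_{p-1}+\varepsilon .
\]

We revisit the proof of Proposition~\ref{prop links}. At a vertex of $\Gamma$, every edge lying on a cycle is now longer than $2\pi/q$. At $x_u$ with $|u|=n\geq1$, the caps give edges of type~2 longer than $2\pi-\alpha_n$, and all edges of type~3 are longer than $\alpha_n$. Only one edge comes from $K_u$. Hence every link has girth strictly greater than $2\pi$.

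Cut each kite along its axis. We obtain a simply connected triangle complex with a proper $G$-action and finitely many orbits of cells. For $\kappa<0$, replace each triangle by the triangle with the same side lengths in the plane of curvature $\kappa$. As $\kappa\to0$, the angles converge to the Euclidean ones. So for $\kappa$ close to $0$, all links still have girth greater than $2\pi$. The resulting complex is $\cat(\kappa)$ by \cite[II.5.2, II.5.6, II.4.1]{BH}, and it remains to rescale the metric.
\end{proof}

\section{Applications}\label{sec appl}

\subsection{Padding relators}

We use words of the kind introduced by Rips \cite{rips}. Let $a,b$ be two distinct elements of $S$. For positive integers $e$ and $n$, put
\[
W(e,n)=a^e\,b^{e(n+1)}\,a^e\,b^{e(n+2)}\cdots a^e\,b^{2en}\,a^e .
\]

\begin{lem}\label{lem padding}
Let $(v_j)_{j\geq1}$ be a finite or infinite sequence of non-empty reduced words. Assume that each $v_j$ contains neither $a^{-1}$ nor $b^{-1}$, and contains at most one letter from $\{a,b\}$. Let $(e_j)$ be positive integers. Then there are integers $n_j$ such that the words $r_j=v_jW(e_j,n_j)$ are cyclically reduced, are not proper powers, and form a set $R$ with $\sigma(R)\leq1/12$.
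\end{lem}

\begin{proof}
Choose the $n_j$ inductively so that
\[
n_j\geq60\cdot2^j,\qquad n_j\geq6+3|v_j|,\qquad e_jn_j\geq2e_{j-1}n_{j-1},
\]
the last condition being void for $j=1$. The words $r_j$ are cyclically reduced, as $v_j$ does not contain $a^{-1}$.

Call a word $ab^la$ with $l\geq2$ a \emph{marker}. The markers of the cyclic word $r_j$ come from the $n_j$ displayed powers of $b$, which we call its blocks. Their exponents are distinct and lie in $(e_jn_j,2e_jn_j]$. These intervals are disjoint for different $j$, and the words $r_j^{-1}$ contain no marker. So each marker occurs at most once among all the cyclic words $r_j^{\pm1}$. It follows that $r_j$ is not a proper power, and that no piece contains a marker or the inverse of a marker.

A subword of the cyclic word $r_j$ that contains no marker meets at most two blocks. Each block has length at most $2e_jn_j$, and consecutive blocks are separated by at most $2e_j+|v_j|$ letters. Hence
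\[
p(r_j)\leq4e_jn_j+3(2e_j+|v_j|)\leq5e_jn_j .
\]
Since $|r_j|\geq e_jn_j^2$, the estimate \eqref{eq blocks} gives $\sigma(R)\leq\sum_j5/n_j\leq1/12$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor rips}]
Write $Q=\langle x_1,\dots,x_k\mid u_1,u_2,\dots\rangle$, where the $u_i$ are non-empty reduced words, and let $S=\{x_1,\dots,x_k,a,b\}$. Apply Lemma~\ref{lem padding}, with all $e_j=1$, to the list consisting of the words $u_i$ and the words
\[
x_i\,y\,x_i^{-1},\qquad x_i^{-1}y\,x_i\qquad(1\leq i\leq k,\ y\in\{a,b\}).
\]
Let $G=\langle S\mid R\rangle$. The relators built from the latter words show that $K=\langle a,b\rangle$ is normal in $G$. Those built from the $u_i$ then give $G/K\cong Q$. As $\sigma(R)\leq1/12$, Theorem~\ref{thm main} provides the action, with a covering bound depending only on $k$.

There are continuum many non-isomorphic groups $Q$ with two generators. A countable group has only countably many finitely generated normal subgroups, so we obtain continuum many non-isomorphic groups $G$. Only countably many of them can have solvable word problem.
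\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor pride}]
Let $S=\{a,b\}$, and let $(v_j,e_j)$ enumerate $\{a,b\}\times\mathbb{N}_{\geq1}$. Let $G$ be the group given by Lemma~\ref{lem padding}. By Theorem~\ref{thm main}, it acts freely and properly on a complex of the required kind.

Finite groups acting on complete $\cat(0)$ spaces have fixed points \cite[II.2.8]{BH}, so $G$ is torsion-free. It is non-trivial by Lemma~\ref{lem cycles}, hence infinite.

In a finite quotient of order $e$, every word $W(e,n)$ is trivial. The relators corresponding to $(a,e)$ and $(b,e)$ then give $a=b=1$. So $G$ has no non-trivial finite quotient. The last assertion follows from Malcev's theorem that finitely generated linear groups are residually finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor torsion}]
Let $R_n$ consist of the words $w^{24n}$, where $w$ runs over the cyclically reduced words in $a,b$ with $1\leq|w|\leq n$ that are not proper powers. In $G_n=\langle a,b\mid R_n\rangle$, every element of length at most $n$ has finite order.

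Suppose that two words $w^{24n}$ and $w'^{\,24n}$ of $R_n^*$ have a common prefix of length $|w|+|w'|$. Then $ww'=w'w$, so $w$ and $w'$ are powers of a common word, and $w=w'$. Hence all pieces have length less than $2n$. By \eqref{eq blocks}, we have $\sigma(R_n)\leq1/12$, and Theorem~\ref{thm main} gives the action and the uniform bounds.

It remains to see that $G_n$ is infinite. The non-trivial elements $a$ and $b$ fix the centres of the caps labelled by $a^{24n}$ and $b^{24n}$ at the identity, and these centres are distinct. The fixed set of a non-trivial element is convex, and it is discrete by Lemma~\ref{lem stab}, so it contains at most one point. Thus $G_n$ has no global fixed point, and it is infinite.
\end{proof}

\end{document}
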